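\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sn}{\mathbb S}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathcal R}
\newcommand{\C}{\mathcal C}
\newcommand{\En}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\dg}{d_{\rm GHP}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Leaf sliding and a diffusion on continuum trees]{Leaf sliding on cladograms and a mass-conserving diffusion on continuum trees}
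\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a local version of Aldous' chain on cladograms, in which the $n$ leaves slide along the tree as Brownian motions. On the time scale $n^{5/2}$, the stationary process converges in Gromov--Hausdorff--Prokhorov path space to a new continuous Markov process that is reversible for the Brownian CRT. We identify its Dirichlet form, which describes transport of mass along branches, and prove that it has a spectral gap. We also show that the relaxation time is of exact order $n^{5/2}$, both for sliding leaves and for the chain on Cayley trees in which leaves hop between adjacent vertices. This is the exponent that polymer physics predicts for diffusion of mass along an annealed random tree.
\end{abstract}

\maketitle

\section{Introduction}

The Brownian continuum random tree (CRT) is the equilibrium of several tree-valued Markov processes. Examples are root growth with regrafting \cite{EPW}, subtree pruning and regrafting \cite{EW}, and Rembart's Branch Merging Markov Chain \cite{Rem}. The best known example comes from Aldous' chain on cladograms \cite{Ald00}, which deletes a leaf and inserts it into a uniform edge. That chain relaxes and mixes in order $n^2$ steps \cite{Sch,FT}. Associated diffusions were constructed by L\"ohr, Mytnik and Winter \cite{LMW} and by Forman, Pal, Rizzolo and Winkel \cite{FPRW}.

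In all these processes, a single step can carry mass between distant parts of the tree. Local dynamics with a known continuum limit include corner flips of the contour function \cite{EL} and the recent R\'emy diffusion of Curien and Marzouk \cite{CM}. The first regrafts large subtrees, and the second creates mass. For local moves that conserve mass, even the time scale is hard to find. For instance, the published bounds for rotations of binary trees leave a gap between $n^{3/2}$ and $n^{2+o(1)}$ steps \cite{AFST}.

Local transport of mass is, however, the mechanism by which randomly branched polymers are thought to change shape. Obukhov, Rubinstein and Duke \cite{ORD} described a ring polymer in a gel as a random tree along which small units of mass diffuse. They predicted a relaxation time of order $n^{5/2}$ when each of the $n$ units moves at rate one. The exponent has a simple heuristic: the net flow through a branch of length $\sqrt n$ during time $t$ has variance $t/\sqrt n$, and the shape changes when this reaches $n^2$. Two questions arise.
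\begin{itemize}
\item Is $n^{5/2}$ the true relaxation time of a random tree whose leaves diffuse along it?
\item Is there a process of continuum trees on this time scale, and what is it?
\end{itemize}

We answer both for the \emph{leaf sliding process}. Take a uniform rooted binary tree with $n$ labelled leaves. Give its internal edges independent standard exponential lengths, and regard its pendant edges as half-lines. The point at which a leaf is attached moves as a Brownian motion on the tree formed by the other $n-1$ leaves, with unit drift towards the root on their half-lines. All $n$ leaves move simultaneously; see Definition \ref{def:slide}. Let $\X^n_t$ be the union of the internal edges at time $2^{3/2}n^{5/2}t$, with distances divided by $\sqrt{2n}$ and mass $1/n$ at each attachment point.

To describe the limit, let $(\T,d,\rho,\mu)$ be a Brownian CRT with length measure $\ell$. For a function $F$ of the tree, let $D_xF$ be its derivative when mass is added at $x$. Let $\nabla F(x)$ be the derivative of $x\mapsto D_xF$ along the skeleton. Thus $\nabla F(x)$ measures the effect of moving mass across $x$. Section \ref{sec:poly} makes this precise for a class of polynomials $F$.

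\begin{theorem}[The scaling limit]\label{thm:main}
The following statements hold.
\begin{enumerate}
\item[(i)] The form
\[
\En(F)=\E\int_{\T}|\nabla F(x)|^2\,\ell(dx),
\]
defined on polynomials, is closable in $L^2$ of the law of $\T$. There is a constant $C$ such that $\Var F(\T)\le C\En(F)$.
\item[(ii)] The stationary processes $(\X^n_t,t\ge0)$ converge in distribution, for uniform convergence on compact time intervals in the Gromov--Hausdorff--Prokhorov metric. The limit $(\X_t,t\ge0)$ is a continuous, stationary, reversible Markov process of Brownian CRTs. Its Dirichlet form is the closure of $\En$.
\end{enumerate}
\end{theorem}

In particular, correlations of $\X$ decay exponentially. As far as we know, this is the first scaling limit for a dynamics on Brownian trees in which mass is conserved and travels along branches in microscopic units. Although the whole tree is eventually renewed, its branch points keep their exact heights over short times (Corollary \ref{cor:frozen}).

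We also answer the first question for a purely discrete model. In the \emph{leaf hopping chain} on trees with vertex set $[n]=\{1,\ldots,n\}$ and root $1$, each leaf moves at rate one to each other neighbour of its parent. This is a local form of the amoeba algorithm of Seitz and Klein \cite{SK}.

\begin{theorem}[Relaxation times]\label{thm:gap}
There are $0<c<C<\infty$ such that, for all $n\ge3$, the unlabelled leaf sliding process and the unlabelled leaf hopping chain both have relaxation time between $cn^{5/2}$ and $Cn^{5/2}$.
\end{theorem}

For the hopping chain we do not prove a scaling limit; see Conjecture \ref{conj}. We also make no claim about ring models in which mass has to follow the contour of the tree.

The proofs rest on two ideas. The first is to read the increasing coupling of uniform trees, due to Luczak and Winkler \cite{LW}, as the motion of a single leaf starting at the root. This bounds the cost of transferring mass between subtrees, and gives both the spectral gap and closability. The second is that sampling $n$ leaves from a Brownian CRT lifts every function of the finite tree to a polynomial whose energy is asymptotically no larger. This identifies the whole domain of the limiting form, so no martingale problem has to be solved.

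Growth couplings were used for mixing bounds by Caraceni and Stauffer \cite{CS}, and their continuum counterpart was studied by Caraceni, Curien and Stephenson \cite{CCS}. Our induction over the first split follows the martingale method of Lu and Yau \cite{LY}; a decomposition at the root is also used for rotations in \cite{AFST}. The polynomials are a subclass of those of Greven, Pfaffelhuber and Winter \cite{GPW}. On a single string of beads, $\En$ resembles the form of the Wasserstein diffusion \cite{vRS}, with the roles of mass and length exchanged.

Section \ref{sec:prelim} collects facts on the Brownian CRT and on cladograms. Section \ref{sec:finite} defines the finite dynamics and proves Theorem \ref{thm:gap}. Section \ref{sec:cont} proves Theorem \ref{thm:main} and applies it to branch points.

\section{Preliminaries}\label{sec:prelim}

Constants $c,C$ may change from line to line.

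\subsection{$\mathbb R$-trees and the Brownian CRT}

A weighted tree is a compact rooted $\mathbb R$-tree $(A,d,\rho,\mu)$ with a finite measure. The space $\mathbb T_w$ of equivalence classes is complete and separable under the Gromov--Hausdorff--Prokhorov metric $\dg$, see \cite{ADH}. Two trees of unit mass are within distance $C\varepsilon$ if some correspondence of distortion at most $\varepsilon$ matches their roots and carries a coupling of their measures.

We write $|x|=d(\rho,x)$ and $\ell$ for length measure. The subtree above $x$ is $A_x=\{y:x\in[[\rho,y]]\}$. For points $x_1,\ldots,x_r$, let $h(x_1,\ldots,x_r)$ be the array whose entry $(i,j)$, for $i\ne j$, is the length of $[[\rho,x_i]]\cap[[\rho,x_j]]$.

The Brownian CRT $\T$ is coded by $2\mathbf e$, for a standard Brownian excursion $\mathbf e$. Let $\T^{(a)}$ be $\T$ with distances multiplied by $\sqrt a$ and masses by $a$. Independent uniform times $U_1,U_2,\ldots$ give leaves $\Sigma_1,\Sigma_2,\ldots$ sampled from $\mu$. Put
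\[
\R_n=\bigcup_{i\le n}[[\rho,\Sigma_i]],\qquad h^{(n)}=h(\Sigma_1,\ldots,\Sigma_n).
\]

\begin{theorem}[\cite{Ald93}; \cite{Pit}, Chapter 7]\label{thm:aldous}
The shape of $\R_n$ is uniform among the $(2n-3)!!$ rooted binary trees with $n$ labelled leaves. Given the shape, the $2n-1$ edge lengths have density proportional to $Le^{-L^2/2}$, where $L$ is their sum. In particular, $L^2/2\sim{\rm Gamma}(n)$, and $L$ is independent of $L^{-1}\R_n$.
\end{theorem}

Let $Z=|\Sigma_1|$, and let $\sigma(y)$ be the point at height $y$ on the spine $[[\rho,\Sigma_1]]$. The subtrees $A_i$ attached to the spine are called beads. We denote their attachment heights by $y_i$ and their masses by $a_i$. They form the $(1/2,1/2)$-string of beads of \cite{PW,Rem}. Set
\[
\nu(a)=(2\pi a^3)^{-1/2},\qquad p_z(a)=z\,\nu(a)e^{-z^2/(2a)}.
\]
These are the L\'evy density and the transition density of a stable subordinator of index $1/2$.

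\begin{theorem}[Spinal decomposition; see \cite{Pit,PW}]
The variable $Z$ has density $\sqrt{2\pi}\,p_z(1)$. Given $Z=z$, the $(y_i,a_i)$ are the jumps on $[0,z]$ of this subordinator, conditioned to equal $1$ at time $z$. Given these, the $A_i$ are independent copies of $\T^{(a_i)}$.
\end{theorem}

Let $\omega_{z,a}$ be the tree built in the same way from a spine of length $z$ and total mass $a$, marked at the top of the spine. Let $\omega^{i_1\ldots i_r}$ be $(\T,\Sigma_1)$ with beads $i_1,\ldots,i_r$ deleted. For nonnegative $G$, the Palm formula for Poisson processes gives
\begin{multline}\label{eq:palm}
\E\sum_{i_1,\ldots,i_r\text{ distinct}}G\big(\omega^{i_1\ldots i_r};(y_{i_j},A_{i_j})_{j\le r}\big)\\
=\sqrt{2\pi}\int_0^\infty\!dz\int_{[0,z]^r}\!dy\int_{s<1}\!da\;p_z(1-s)\prod_{j}\nu(a_j)\;
\E\,G\big(\omega_{z,1-s};(y_j,\T_j^{(a_j)})_{j\le r}\big).
\end{multline}
Here $s=a_1+\cdots+a_r$, and the trees on the right are independent.

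\subsection{Cladograms with edge lengths}

Let $\Sn_n$ be the set of symmetric nonnegative arrays $h=(h_{ij})_{i\ne j\in[n]}$ such that $h_{ij}\ge\min(h_{ik},h_{jk})$ for distinct $i,j,k$. We give it the supremum metric. The space $\Sn_1$ is a point. A function on $\Sn_n$ is \emph{symmetric} if it is invariant under permutations of $[n]$. We write $h_I$ for the restriction of $h$ to an index set $I$.

For $h\in\Sn_n$, take $n$ copies of $[0,\infty)$, called rays, and identify rays $i$ and $j$ along $[0,h_{ij}]$. Call the resulting tree $R(h)$. The \emph{foot} $x_i$ of leaf $i$ is the point of ray $i$ at height $\max_{j\ne i}h_{ij}$; it is the root if $n=1$. The \emph{core} $\C(h)\in\mathbb T_w$ is $\bigcup_i[[\rho,x_i]]$ with the measure $n^{-1}\sum_i\delta_{x_i}$.

Let $\pi_n$ be the law on $\Sn_n$ under which the shape is uniform binary and the $n-1$ internal edges, including the root edge, have independent ${\rm Exp}(1)$ lengths.

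Every element of $\Sn_n$ is uniquely of the form $h\oplus x$, where $h\in\Sn_{n-1}$ and $x\in R(h)$ is the foot of leaf $n$. Put $\lambda_h(dx)=e^{-d(x,\C(h))}\ell(dx)$. Then
\begin{equation}\label{eq:remy}
\pi_n(f)=\frac1{2n-3}\int\pi_{n-1}(dh)\int_{R(h)}f(h\oplus x)\,\lambda_h(dx).
\end{equation}
Indeed, on each shape both measures have density $e^{-L}/(2n-3)!!$, where $L$ is the length of the core.

Take independent variables $\gamma_n\sim{\rm Gamma}(n-1/2)$, $n\ge1$, independent of $\mathbf e$ and $(U_i)$. We denote the common probability space by $\Omega$ and set
\[
H_n=\sqrt{2\gamma_n}\,h^{(n)}.
\]

\begin{lemma}\label{lem:sample}
The array $H_n$ has law $\pi_n$. For $n\ge2$ and $f\ge0$,
\begin{equation}\label{eq:sample}
(2n-3)\pi_n(f)=\E\Big[\sqrt{2\gamma_{n-1}}\int_{\R_{n-1}}f\big(\sqrt{2\gamma_{n-1}}\,(h^{(n-1)}\oplus x)\big)\,\ell(dx)\Big].
\end{equation}
Under $\pi_n$, the height of the core has $p$-th moment at most $C_pn^{p/2}$.
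\end{lemma}

\begin{proof}
If $G\sim{\rm Gamma}(n)$ is independent of $\gamma_n$, then $2\sqrt{\gamma_nG}\sim{\rm Gamma}(2n-1)$ by the duplication formula. By Theorem \ref{thm:aldous}, all $2n-1$ edges of $\sqrt{2\gamma_n}\R_n$ therefore have independent ${\rm Exp}(1)$ lengths. Given $H_n=h$, the mean of the length measure of this tree is $\lambda_h$. Applying this with $n-1$ in place of $n$ turns \eqref{eq:remy} into \eqref{eq:sample}. Finally, the height of $\C(H_n)$ is at most $2\sqrt{2\gamma_n}\max\mathbf e$.
\end{proof}

\begin{lemma}\label{lem:core}
The map $\C:\Sn_n\to\mathbb T_w$ is Lipschitz, with a constant independent of $n$. Moreover, $\|\dg(\C(h^{(n)}),\T)\|_p\le C_pn^{-1/6}$ for $n\ge2$ and $1\le p<\infty$.
\end{lemma}

\begin{proof}
Points at heights $r,r'$ on rays $i,j$ are at distance $r+r'-2\min(r,r',h_{ij})$, where $h_{ii}=\infty$. Given $h$ and $h'$, match the points of ray $i$ at heights $\theta|x_i|$ and $\theta|x_i'|$, for $\theta\in[0,1]$. This correspondence matches roots and feet, and has distortion at most $4\|h-h'\|_\infty$.

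Let $K$ be the $1/3$-H\"older constant of $\mathbf e$, and let $\Delta$ be the Kolmogorov--Smirnov statistic of $U_1,\ldots,U_n$. The quantile coupling pairs each time in $[0,1]$ with some $U_i$ within distance $\Delta$. Each $U_i$ is within $2\Delta$ of another $U_j$, and the foot of leaf $i$ lies on $[[\Sigma_i,\Sigma_j]]$. Hence $\dg(\C(h^{(n)}),\T)\le CK\Delta^{1/3}$. Now $K$ has all moments and $\|\Delta\|_p\le C_pn^{-1/2}$.
\end{proof}

Let $T_m$ be a uniform tree on $[m]$ rooted at $1$, with its labels forgotten. Its expected height is at most $C\sqrt m$, see \cite{RS}.

\begin{theorem}[\cite{LW}, Theorem 4.1; see also \cite{LPS}, Theorem 2.1]\label{thm:LW}
Uniform plane binary trees with $m$ and $m+1$ leaves can be coupled so that the second arises by giving two children to a leaf of the first. The trees $T_m$ and $T_{m+1}$ can be coupled so that the second arises by attaching a leaf to the first.
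\end{theorem}

\section{Leaf sliding on finite trees}\label{sec:finite}

\subsection{The two dynamics}

For a Lipschitz function $f$ on $\Sn_n$, the function $x\mapsto f(h\oplus x)$ is Lipschitz on $R(h)$. Let $\partial_nf(h\oplus x)$ be its derivative with respect to the height of $x$. To have a definition at every point, we take the upper derivative from the side of the root, and $0$ at the root. Define $\partial_if$ by relabelling, and set
\begin{equation}\label{eq:En}
\En_n(f)=\sum_{i=1}^n\pi_n\big(|\partial_if|^2\big).
\end{equation}
By \eqref{eq:remy}, each summand is an integral of Sobolev forms on metric trees with finitely many edges, and so it is closable. Hence $\En_n$ is closable on compactly supported Lipschitz functions. Its closure is a regular, strongly local Dirichlet form. By a cutoff, the domain contains all bounded Lipschitz functions, and $\En_n(1)=0$. It therefore defines a conservative diffusion \cite[Chapter 7]{FOT}.

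\begin{definition}[Leaf sliding process]\label{def:slide}
The leaf sliding process $(Y^n_t,t\ge0)$ is the diffusion on $\Sn_n$ associated with $\En_n$, started from $\pi_n$. We put
\[
c_n=2^{3/2}n^{5/2},\qquad \X^n_t=\C\big(Y^n_{c_nt}/\sqrt{2n}\big).
\]
\end{definition}

By \eqref{eq:remy}, the $i$-th summand of \eqref{eq:En} moves the foot of leaf $i$ with generator $\partial_i^2$ on the core of the other leaves and $\partial_i^2-\partial_i$ outside it. The foot is reflected at the root and chooses directions uniformly at branch points. This is the motion described in the introduction.

The relaxation time of the unlabelled process is the supremum of $\Var_{\pi_n}(f)/\En_n(f)$ over symmetric bounded Lipschitz $f$.

\begin{definition}[Leaf hopping chain]
In a tree on $[n]$ with root $1$, call a vertex $u\neq1$ of degree one a leaf. For each leaf $u$ with parent $v$, and each neighbour $w\ne u$ of $v$, the edge $uv$ is replaced by $uw$ at rate one.
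\end{definition}

The rates are symmetric, so the uniform law is reversible. Let $\Gamma f(T)$ be half the sum of the squared increments of $f$ over all moves from $T$. The relaxation time of the unlabelled chain is the supremum of $\Var f(T_n)/\E\,\Gamma f(T_n)$ over functions $f$ of unlabelled rooted trees.

\subsection{Growing a tree by moving one leaf}

For $M\ge1$, put
\[
w_M(r)=(1+r/\sqrt M)^{-2},\qquad W_M(r)=\int_0^rw_M(u)\,du\le\sqrt M.
\]

\begin{lemma}\label{lem:grow}
Let $1\le m\le M$, and let $f$ be symmetric, bounded and Lipschitz on $\Sn_{m+1}$. Then
\[
\Big|\pi_{m+1}(f)-\int f(h\oplus\rho)\,\pi_m(dh)\Big|^2\le C\sqrt M\;\pi_{m+1}\Big(\sum_iw_M(|x_i|)\,|\partial_if|^2\Big).
\]
\end{lemma}

\begin{proof}
Without its planar order, a uniform plane binary tree has the same unlabelled shape as a sample from $\pi_m$. By Theorem \ref{thm:LW}, we can thus find $h\sim\pi_m$ and a random leaf $J$ with the following property. If $y$ lies on ray $J$ at an independent ${\rm Exp}(1)$ distance above $x_J$, then $h\oplus y$ has law $\pi_{m+1}$ up to labels.

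The difference to be bounded equals $\E\int_{[[\rho,y]]}\partial_{m+1}f(h\oplus x)\,\ell(dx)$. By Cauchy--Schwarz, its square is at most
\[
\E\int_0^{|y|}\frac{dr}{w_M(r)}\;\cdot\;\E\int_{[[\rho,y]]}w_M(|x|)\,|\partial_{m+1}f(h\oplus x)|^2\,\ell(dx).
\]
The first factor is at most $2\E[|y|+|y|^3/M]\le C\sqrt M$, by Lemma \ref{lem:sample}. For the second, note that $\PP(x\in[[\rho,y]]\mid h)\le e^{-d(x,\C(h))}$. By \eqref{eq:remy}, that factor is at most $(2m-1)\pi_{m+1}\big(w_M(|x_{m+1}|)|\partial_{m+1}f|^2\big)$. Symmetry completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}

\subsubsection{Sliding leaves}

The upper bound is the case $m=n$ of the next statement, since $W_n\le\sqrt n$.

\begin{proposition}\label{prop:gap}
There is a constant $K$ such that, for $1\le m\le n$ and symmetric bounded Lipschitz $f$ on $\Sn_m$,
\[
\Var_{\pi_m}(f)\le K\sqrt n\;\pi_m\Big(\sum_i\big(m^2+nW_n(|x_i|)\big)|\partial_if|^2\Big).
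\]
\end{proposition}

\begin{proof}
Fix $n$, write $w=w_n$ and $W=W_n$, and use induction on $m$. The case $m=1$ is trivial.

For $m\ge2$, let $\xi$ be the length of the root edge, and let $\kappa\le m/2$ be the size of the smaller subtree at the first branch point. These are independent. Given both, the two subtrees are independent with laws $\pi_\kappa$ and $\pi_{m-\kappa}$, up to labels. In terms of Catalan numbers,
\[
q(a):=\PP(\kappa=a)=(2-\one_{\{a=m/2\}})\frac{{\rm Cat}_{a-1}{\rm Cat}_{m-a-1}}{{\rm Cat}_{m-1}}\asymp a^{-3/2},
\]
uniformly in $1\le a\le m/2$. Put
\[
F_t(a)=\E[f\mid\xi=t,\kappa=a],\qquad F_t(0)=\E[f\mid\xi>t].
\]

The function $u(t)=F_t(0)$ satisfies $u'=u-\sum_aq(a)F_t(a)$. Integrating $(e^{-t}u^2)'$ gives $\E[u(\xi)^2-2u(\xi)F_\xi(\kappa)]=-u(0)^2$. This proves the following identity, known from survival analysis \cite{EJ}:
\[
\Var F_\xi(\kappa)=\E\big(F_\xi(\kappa)-F_\xi(0)\big)^2.
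\]
Cauchy--Schwarz now gives
\begin{equation}\label{eq:steps}
\Var F_\xi(\kappa)\le m\sum_{1\le b\le m/2}\PP(\kappa\ge b)\int_0^\infty\big(F_t(b)-F_t(b-1)\big)^2e^{-t}\,dt.
\end{equation}

Let $b\ge2$. Consider the tree that has, at height $t$, one single leaf and independent subtrees with laws $\pi_{b-1}$ and $\pi_{m-b}$. The single leaf sits at the root of both subtrees. Apply Lemma \ref{lem:grow} in the first subtree, conditionally on the second. This compares the mean of $f$ with $F_t(b)$. Applying it in the second subtree compares the same mean with $F_t(b-1)$. Hence
\[
\big(F_t(b)-F_t(b-1)\big)^2\le C\sqrt n\,\big(G_t(b)+G_t(b-1)\big),
\]
where $G_t(a)=\E[\sum_i|\partial_if|^2\mid\xi=t,\kappa=a]$. We have $\PP(\kappa\ge b)\le Cb^{-1/2}$, which is at most $Caq(a)$ for $a\in\{b-1,b\}$. The terms $b\ge2$ in \eqref{eq:steps} thus add up to at most $C\sqrt n\,\E[m\kappa\sum_i|\partial_if|^2]$.

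For $b=1$, apply Lemma \ref{lem:grow} to the function $h\mapsto f((t+h_{ij})_{i\neq j})$ on $\Sn_m$. By lack of memory,
\[
\big(F_t(1)-F_t(0)\big)^2\le C\sqrt n\;\E\Big[\sum_iw(|x_i|-t)|\partial_if|^2\,\Big|\,\xi>t\Big].
\]
Integrating against $e^{-t}dt$ and adding the other terms, we find an absolute constant $K$ such that
\begin{equation}\label{eq:first}
\Var F_\xi(\kappa)\le K\sqrt n\;\E\sum_i\big(m\kappa+nW(|x_i|)-nW(|x_i|-\xi)\big)|\partial_if|^2.
\end{equation}

Let $m_i$ be the size of the subtree containing leaf $i$. Tensorisation of the variance and the induction hypothesis give
\begin{equation}\label{eq:second}
\E\Var(f\mid\xi,\kappa)\le K\sqrt n\;\E\sum_i\big(m_i^2+nW(|x_i|-\xi)\big)|\partial_if|^2.
\end{equation}
Since $m_i^2+m\kappa\le m(m-\kappa)+m\kappa=m^2$, adding \eqref{eq:first} and \eqref{eq:second} closes the induction.
\end{proof}

For the lower bound we use Lemma \ref{lem:ustat} below, whose proof depends only on Section \ref{sec:prelim}. The variable $F(\T)=\E[\min(h^{(2)}_{12},1)\mid\mathbf e]$ is positive, and is arbitrarily small with positive probability. So it is not constant. Parts (i) and (iii) of that lemma provide symmetric functions on $\Sn_n$ whose variances tend to $\Var F(\T)>0$ and whose energies are $O(n^{-5/2})$.

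\subsubsection{Hopping leaves}

Write $T+v$ for $T$ with a new leaf attached to $v$. By Cayley's formula, for $m\ge2$ and any function $G$ of an unlabelled rooted tree with a marked vertex,
\begin{equation}\label{eq:count}
\E\sum_{u\text{ leaf of }T_m}G(T_m-u,{\rm parent}(u))=\Big(1-\frac1m\Big)^{m-2}\E\sum_{v\in T_{m-1}}G(T_{m-1},v).
\end{equation}
The prefactor lies in $[e^{-1},1]$. In particular,
\begin{equation}\label{eq:hopform}
\E\,\Gamma f(T_m)=\Big(1-\frac1m\Big)^{m-2}\E\sum_{vw\text{ edge of }T_{m-1}}\big(f(T_{m-1}+v)-f(T_{m-1}+w)\big)^2.
\end{equation}
In the coupling of Theorem \ref{thm:LW}, move the new leaf from the root to its final position. Cauchy--Schwarz and \eqref{eq:hopform} give
\begin{equation}\label{eq:hopgrow}
\big|\E f(T_m)-\E f(T_{m-1}+\rho)\big|^2\le C\sqrt m\;\E\,\Gamma f(T_m).
\end{equation}

We show by induction on $m\le n$ that $\Var f(T_m)\le K\sqrt n\,m^2\,\E\,\Gamma f(T_m)$. Let $v$ be the child of the root on the path to vertex $2$. Deleting the edge $\rho v$ leaves a tree of size $\beta$ rooted at $\rho$ and a tree rooted at $v$. Given $\beta=b$, they are independent copies of $T_b$ and $T_a$, where $a=m-b$. By Stirling's formula,
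\[
q(b):=\PP(\beta=b)=\binom{m-2}{a-1}\frac{a^{a-1}b^{b-2}}{m^{m-2}}\asymp\Big(\frac ma\Big)^{1/2}b^{-3/2}.
\]
Summing this estimate separately for $b\le m/2$ and $b>m/2$ gives
\begin{equation}\label{eq:tail}
\PP(\beta>b)\le Cq(b')\min(b',m-b'),\qquad b'\in\{b,b+1\},\quad b\le m-2.
\end{equation}

Let $F(b)=\E[f\mid\beta=b]$ and $G(b)=\E[\Gamma f\mid\beta=b]$. Form $T'$ by joining independent copies of $T_b$ and $T_{a-1}$ by the edge $\rho v$. We pass from $F(b)$ to $F(b+1)$ through $\E f(T'+v)$ and $\E f(T'+\rho)$. By \eqref{eq:hopgrow}, the first and last differences have squares at most $C\sqrt n\,G(b)$ and $C\sqrt n\,G(b+1)$. The middle difference corresponds to one hop from $v$ to $\rho$. Its square is at most $2eG(b)$, by \eqref{eq:count} applied to $T_a$. Hence, by \eqref{eq:tail},
\begin{align*}
\Var F(\beta)&\le m\sum_{b=1}^{m-2}\PP(\beta>b)\big(F(b+1)-F(b)\big)^2\\
&\le K\sqrt n\;\E\big[m\min(\beta,m-\beta)\,\Gamma f\big]
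\end{align*}
for an absolute constant $K$. Moves within the two parts are distinct moves of the whole tree. The induction hypothesis therefore bounds $\E\Var(f\mid\beta)$ by $K\sqrt n\,\E[\max(\beta,m-\beta)^2\,\Gamma f]$. The two weights add up to at most $m^2$, which proves the upper bound.

For the lower bound, let $s_w$ be the size of the subtree above $w$, and take $f=\sum_{w\ne\rho}\binom{s_w}2$. If $w$ is a child of $v$, then $f(T+w)-f(T+v)=s_w(T)$. Since $\sum_{w\neq\rho}s_w^2$ is at most $n^2$ times the height, \eqref{eq:hopform} gives $\E\,\Gamma f(T_n)\le Cn^{5/2}$. On the other hand, $f$ is the sum, over pairs of vertices, of the height of their last common ancestor. By \cite{Ald93}, $n^{-5/2}f(T_n)$ converges in law to the nonconstant variable $\frac12\E[h^{(2)}_{12}\mid\mathbf e]$. Fatou's lemma gives $\Var f(T_n)\ge cn^5$ for large $n$. Adjusting $c$ covers the remaining $n\ge3$. \qed

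\section{Leaf sliding on continuum trees}\label{sec:cont}

\subsection{Polynomials and their gradients}\label{sec:poly}

\begin{definition}[Polynomial]
A polynomial is a function on $\mathbb T_w$ of the form
\[
F(A)=\sum_{r=0}^k\int\varphi_r\big(h(x_1,\ldots,x_r)\big)\,d\mu^{\otimes r}.
\]
Here $\varphi_0,\varphi_1$ are constants, and $\varphi_r$ is symmetric, bounded and Lipschitz on $\Sn_r$. For $x\in A$ we set
\begin{align*}
D_xF&=\sum_{r\ge1}r\int\varphi_r\big(h(x_1,\ldots,x_{r-1},x)\big)\,d\mu^{\otimes(r-1)},\\
\nabla F(x)&=\sum_{r\ge2}r\int\partial_r\varphi_r\big(h(x_1,\ldots,x_{r-1},x)\big)\one_{\{x\in\bigcup_{i<r}[[\rho,x_i]]\}}\,d\mu^{\otimes(r-1)}.
\end{align*}
\end{definition}

By Fubini's theorem, $D_xF-D_\rho F=\int_{[[\rho,x]]}\nabla F\,d\ell$. Let $\mathcal H$ be the $L^2$ space of functions $\zeta(\T,x)$ of a tree with a marked point, with norm $\|\zeta\|_{\mathcal H}^2=\E\int_\T\zeta^2\,d\ell$. Since $\E\,\ell(\R_r)<\infty$, Jensen's inequality gives $\En(F)=\|\nabla F\|_{\mathcal H}^2<\infty$. Proposition \ref{prop:closable} will show that $\nabla F\in\mathcal H$ depends only on the random variable $F(\T)$, and not on the choice of the $\varphi_r$.

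Polynomials are dense in $L^2$ of the law of $\T$. Indeed, if $f$ is bounded and Lipschitz on $\mathbb T_w$, then by Lemma \ref{lem:core} the variables $\E[f(\C(h^{(n)}))\mid\mathbf e]$ are polynomials and converge to $f(\T)$.

As an example, let $\psi$ be bounded with compact support, and let $\varphi_2(h)=\int_0^{h_{12}}\psi$. Then
\[
F=\int_\T\psi(|x|)\,\mu(\T_x)^2\,\ell(dx),\qquad\nabla F(x)=2\psi(|x|)\,\mu(\T_x).
\]

We discretise a polynomial by giving each leaf mass $1/N$. For $h\in\Sn_n$, put
\[
F^N_n(h)=\sum_rN^{-r}\sum_{I}\varphi_r\big(h_I/\sqrt{2N}\big),
\]
where $I$ runs over $r$-tuples of distinct elements of $[n]$.

\begin{lemma}\label{lem:ustat}
Let $F$ be a polynomial, and let $N\to\infty$ with $n/N\to a\in(0,\infty)$. Then
\begin{enumerate}
\item[(i)] $F^N_n(H_n)\to F(\T^{(a)})$ in $L^2(\Omega)$;
\item[(ii)] $N\,\E\big[F^N_{n+1}(H_n\oplus\rho)-F^N_n(H_n)\big]\to\E\,D_\rho F(\T^{(a)})$;
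\item[(iii)] $c_N\En_n(F^N_n)\to\En^{(a)}(F):=\E\int_{\T^{(a)}}|\nabla F|^2\,d\ell$.
\end{enumerate}
The limits in {\rm(ii)} and {\rm(iii)} are continuous in $a$.
\end{lemma}

\begin{proof}
We have $H_n/\sqrt{2N}=\sqrt{\gamma_n/N}\,h^{(n)}$, and $\gamma_n/N\to a$ in $L^2$. The $\varphi_r$ are bounded and continuous. So (i), (ii) and the continuity in (ii) follow from the law of large numbers for $U$-statistics, given $\mathbf e$, and dominated convergence.

For an $(r-1)$-tuple $I$ and $s>0$, let
\[
\psi^I_s(x)=\partial_r\varphi_r\big(s\,h((\Sigma_i)_{i\in I},x)\big)\one_{\{x\in\bigcup_{i\in I}[[\rho,\Sigma_i]]\}}.
\]
As a function of $s$, this is bounded in $L^2(\PP\otimes\ell)$. It is also continuous there. Indeed, by Theorem \ref{thm:aldous}, $\|\psi^I_s-\psi^I_{s'}\|^2$ is the integral of $|\partial_r\varphi_r(sh)-\partial_r\varphi_r(s'h)|^2$ against a finite measure that has a Lebesgue density on each shape. Dilations act continuously on locally square integrable functions, and $\partial_r\varphi_r$ is bounded.

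Put $S=\sqrt{\gamma_{n-1}/N}$. Symmetry and \eqref{eq:sample} give
\[
c_N\En_n(F^N_n)=\frac{2n}{2n-3}\,\E\Big[S\int_\T\Big(\sum_{r\ge2}rN^{-(r-1)}\sum_I\psi^I_S(x)\Big)^2\ell(dx)\Big],
\]
where $I$ runs over $(r-1)$-tuples of distinct elements of $[n-1]$. Expand the square. Pairs of tuples with a common index contribute $O(1/N)$. For disjoint tuples $I,I'$ of lengths $r-1,r'-1$, the function $J_{r,r'}(s)=\E\int\psi^I_s\psi^{I'}_s\,d\ell$ is bounded and continuous. The limit is therefore
\[
\sqrt a\sum_{r,r'}rr'a^{r+r'-2}J_{r,r'}(\sqrt a).
\]
This equals $\En^{(a)}(F)$ and is continuous in $a$.
\end{proof}

\subsection{Proof of the main result}

There are three steps: closability of $\En$, convergence of the forms, and tightness.

\subsubsection{Moving mass between two beads}

The function $a\mapsto\E F(\T^{(a)})$ is smooth. To see this, use Theorem \ref{thm:aldous} and a change of variables to move the factor $\sqrt a$ into the density of the total length of $\R_r$. The continuum form of Lemma \ref{lem:grow} is as follows.

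\begin{lemma}\label{lem:contgrow}
There is an absolute constant $C$ such that, for every polynomial $F$ and $a>0$,
\[
\Big|\frac{d}{da}\E F(\T^{(a)})-\E\,D_\rho F(\T^{(a)})\Big|\le Ca^{1/4}\,\En^{(a)}(F)^{1/2}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:grow} with $M=m$, the increment $\pi_{m+1}(F^N_{m+1})-\pi_m(F^N_m)$ differs from $\E[F^N_{m+1}(H_m\oplus\rho)-F^N_m(H_m)]$ by at most
\[
\frac CN\Big(\frac mN\Big)^{1/4}\big(c_N\En_{m+1}(F^N_{m+1})\big)^{1/2}.
\]
Sum over $aN\le m<a'N$. The limits in Lemma \ref{lem:ustat} hold along every sequence and are continuous, so the convergence is uniform in this range. We obtain the asserted inequality integrated over $[a,a']$. Divide by $a'-a$ and let $a'\downarrow a$.
\end{proof}

\begin{proposition}\label{prop:closable}
Suppose that polynomials $F_k$ satisfy $F_k(\T)\to0$ in $L^2$ and $\nabla F_k\to\zeta_0$ in $\mathcal H$. Then $\zeta_0=0$.
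\end{proposition}

\begin{proof}
Choose a $C^1$ function $u\ge0$, supported in $(1,2)$, with $\int u\nu=1$. Put $u_\delta(a)=\sqrt\delta\,u(a/\delta)$, so that $\int u_\delta\nu=1$. At most $1/\delta$ beads have mass above $\delta$. Therefore
\begin{equation}\label{eq:udelta}
u_\delta\le C\delta^{1/2},\qquad\sum_iu_\delta(a_i)\le C\delta^{-1/2}.
\end{equation}
Fix a bounded continuous function $\beta$ on $[0,\infty)^2$. Fix also a bounded Lipschitz function $\Psi$ of a weighted tree with a marked point, which vanishes when the height of the mark exceeds some constant. For $\zeta\in\mathcal H$, define
\[
\Lambda_\delta(\zeta)=\E\sum_{i\ne j}\Psi(\omega^{ij})\,\beta(y_i,y_j)\,u_\delta(a_i)u_\delta(a_j)\int_{y_j}^{y_i}\zeta(\sigma(y))\,dy.
\]
This is a bounded linear functional on $\mathcal H$, by \eqref{eq:udelta} and
\begin{equation}\label{eq:spine}
\E\int_0^Z\zeta(\sigma(y))^2\,dy=\E\int_\T\mu(\T_x)\,\zeta(x)^2\,\ell(dx).
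\end{equation}

\emph{Step 1: integration by parts.} We claim that, for every polynomial $F$,
\begin{equation}\label{eq:ibp}
|\Lambda_\delta(\nabla F)|\le C_\delta\|F(\T)\|_2+C\delta^{1/4}\|\nabla F\|_{\mathcal H}.
\end{equation}
Neither constant depends on $F$, and $C$ does not depend on $\delta$.

Fix a marked tree $\omega$ and two heights $y,y'$ on its spine. Graft independent copies $A$ of $\T^{(a)}$ and $B$ of $\T^{(b)}$ at these heights. Let $\Theta(a,b)$ be the mean of $F$ on the resulting tree. It is smooth, for the reason given before Lemma \ref{lem:contgrow}.

With $\omega$ and $B$ fixed, $F$ is a polynomial in $A$. Its gradient is the restriction of $\nabla F$ to $A$, and its mass derivative at the root of $A$ is $D_{\sigma(y)}F$. The same holds with $A$ and $B$ exchanged. For $a,b\le2\delta$, two applications of Lemma \ref{lem:contgrow} give
\begin{equation}\label{eq:theta}
\E\int_{y'}^y\nabla F(\sigma(r))\,dr=(\partial_a-\partial_b)\Theta(a,b)+R,\qquad
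R^2\le C\sqrt\delta\;\E\int_{A\cup B}|\nabla F|^2\,d\ell.
\end{equation}

Write $\Lambda_\delta(\nabla F)$ by means of \eqref{eq:palm} with $r=2$, and insert \eqref{eq:theta}. The factor $p_z(1-s)$ and the law of $\omega_{z,1-s}$ depend on $(a,b)$ only through $s=a+b$. So we can integrate by parts at fixed $s$. With $v=u_\delta\nu$, this replaces
\[
v(a)v(b)(\partial_a-\partial_b)\Theta\qquad\text{by}\qquad\big(v(a)v'(b)-v'(a)v(b)\big)\Theta.
\]
Reading \eqref{eq:palm} backwards, this part of $\Lambda_\delta(\nabla F)$ equals
\[
\E\Big[F(\T)\sum_{i\ne j}\Psi(\omega^{ij})\beta(y_i,y_j)\frac{v(a_i)v'(a_j)-v'(a_i)v(a_j)}{\nu(a_i)\nu(a_j)}\Big].
\]
The sum has at most $\delta^{-2}$ nonzero terms and is bounded by a constant $C_\delta$.

By Cauchy--Schwarz and \eqref{eq:palm}, the part containing $R$ is at most
\[
C\delta^{1/4}\Big(\E\sum_{i\ne j}u_\delta(a_i)u_\delta(a_j)\Big)^{1/2}\Big(\E\sum_{i\ne j}u_\delta(a_i)u_\delta(a_j)\int_{A_i\cup A_j}|\nabla F|^2\,d\ell\Big)^{1/2}.
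\]
For small $\delta$ the first expectation is bounded, by \eqref{eq:palm} and the inequality
\begin{equation}\label{eq:pz}
p_z(1-s)\le2^{3/2}p_z(1),\qquad0\le s\le1/2.
\end{equation}
The second is at most $C\|\nabla F\|_{\mathcal H}^2$ by \eqref{eq:udelta}. This proves \eqref{eq:ibp}. Applying it to $F_k$ and letting $k\to\infty$ gives
\begin{equation}\label{eq:small}
|\Lambda_\delta(\zeta_0)|\le C\delta^{1/4}\|\zeta_0\|_{\mathcal H}.
\end{equation}

\emph{Step 2: the limit $\delta\to0$.} Let $M_\delta$ be the measure on $[0,Z]$ with an atom of size $u_\delta(a_i)$ at each $y_i$. For bounded continuous $\chi$, formula \eqref{eq:palm} with $r=1,2$ and \eqref{eq:pz} show that
\[
\E\Big(\int\chi\,dM_\delta-\int_0^Z\chi(y)\,dy\Big)^2\longrightarrow0.
\]
The diagonal terms here are $O(\sqrt\delta)$. So $M_\delta$ converges weakly, in probability, to Lebesgue measure on $[0,Z]$. Using \eqref{eq:palm} with $r\le6$, we also see that the total mass of $M_\delta$ is bounded in $L^6$.

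By compactness of $\T$, the beads of mass at most $2\delta$ have uniformly small diameter as $\delta\to0$. Hence $\Psi(\omega^{ij})\to\Psi(\T,\Sigma_1)$, uniformly over the pairs that contribute. The integral $\int_{y'}^y\zeta_0(\sigma(r))\,dr$ is continuous in $(y,y')$ and vanishes on the diagonal. The $L^6$ bound and \eqref{eq:spine} give uniform integrability. Passing to the limit in \eqref{eq:small} yields
\[
\E\Big[\Psi(\T,\Sigma_1)\int_0^Z\!\!\int_0^Z\beta(y,y')\int_{y'}^y\zeta_0(\sigma(r))\,dr\,dy\,dy'\Big]=0.
\]
As $\Psi$ and $\beta$ are arbitrary, $\zeta_0$ vanishes almost everywhere on the spine, almost surely. Since $\mu(\T_x)>0$ for $\ell$-almost every $x$, \eqref{eq:spine} gives $\zeta_0=0$.
\end{proof}

From now on, $\En$ denotes the closed form.

\subsubsection{Sampling leaves and convergence of the forms}

Let $b_n=n+n^{2/3}$. For symmetric $f\in L^2(\pi_n)$, define a function $V_nf$ of the tree by
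\[
(V_nf)(\T)=\E\big[f(H_n)\one_{\{\gamma_n\le b_n\}}\,\big|\,\mathbf e\big].
\]
The next inequality holds for every $f$ of finite energy, and its constant tends to $1$.

\begin{lemma}\label{lem:lift}
If $f$ is symmetric and in the domain of $\En_n$, then $V_nf$ is in the domain of $\En$, and
\[
\En(V_nf)\le(b_n/n)^{3/2}\,c_n\En_n(f).
\]
\end{lemma}

\begin{proof}
The map $V_n$ is an $L^2$ contraction and $\En$ is closed. So we may assume that $f$ is bounded and Lipschitz. Then $V_nf$ is the polynomial with $\varphi_n(h)=\E[f(\sqrt{2\gamma_n}\,h);\gamma_n\le b_n]$. For almost every $x$,
\[
\nabla V_nf(x)=n\,\E\Big[\sqrt{2\gamma_n}\,\partial_nf\big(\sqrt{2\gamma_n}(h^{(n-1)}\oplus x)\big)\one_{\{x\in\R_{n-1},\,\gamma_n\le b_n\}}\,\Big|\,\mathbf e\Big].
\]
By Jensen's inequality,
\[
\En(V_nf)\le n^2\,\E\Big[2\gamma_n\one_{\{\gamma_n\le b_n\}}\int_{\R_{n-1}}\big|\partial_nf\big(\sqrt{2\gamma_n}(h^{(n-1)}\oplus x)\big)\big|^2\,\ell(dx)\Big].
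\]
The law of $\gamma_n$ has density $\gamma/(n-3/2)$ with respect to that of $\gamma_{n-1}$. Also $2\gamma^2\le\sqrt2\,b_n^{3/2}\sqrt{2\gamma}$ for $\gamma\le b_n$. Hence \eqref{eq:sample} gives
\[
\En(V_nf)\le\frac{\sqrt2\,n^2b_n^{3/2}}{n-3/2}\,(2n-3)\,\pi_n\big(|\partial_nf|^2\big)=2^{3/2}\,n\,b_n^{3/2}\,\En_n(f).\qedhere
\]
\end{proof}

We place all the forms on the single space $L^2(\Omega)$. Put $Q_n(u)=c_n\En_n(f)$ if $u=f(H_n)$ for a symmetric $f$ in the domain of $\En_n$. Put $Q(u)=\En(F)$ if $u=F(\T)$ for $F$ in the domain of $\En$. In all other cases the value is $+\infty$.

\begin{proposition}\label{prop:mosco}
The forms $Q_n$ converge to $Q$ in the sense of Mosco:
\begin{enumerate}
\item[(i)] every $u$ is the strong limit of some $u_n$ with $\limsup Q_n(u_n)\le Q(u)$;
\item[(ii)] if $u_n\to u$ weakly, then $Q(u)\le\liminf Q_n(u_n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
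For polynomials, (i) is Lemma \ref{lem:ustat} with $N=n$. A diagonal argument extends it to the domain of $\En$.

For (ii), we may assume that $u_n=f_n(H_n)$ with $f_n$ symmetric and of finite energy. We first show that $u=\E[u\mid\mathbf e]$. Consider a product $\xi=\xi_1\xi_2\xi_3$ of bounded functions of $\mathbf e$, of $(U_1,\ldots,U_r)$ and of $(\gamma_1,\ldots,\gamma_r)$. Let $n>r$. In $\E[u_n\xi]$ we may replace $\xi_3$ by its mean, by independence. We may replace $\xi_2$ by its average over permutations of $U_1,\ldots,U_n$, by symmetry. That average tends to $\E\xi_2$ in $L^2$. Thus $\E[u\xi]=\E[u\,\E[\xi\mid\mathbf e]]$, which proves the claim.

The variables $\E[u_n\mid\mathbf e]$ therefore converge weakly to $u$. By conditional Cauchy--Schwarz,
\[
\big\|\E[u_n\mid\mathbf e]-(V_nf_n)(\T)\big\|_2\le\|u_n\|_2\,\PP(\gamma_n>b_n)^{1/2}\longrightarrow0.
\]
So $(V_nf_n)(\T)\to u$ weakly. Closed forms are weakly lower semicontinuous, and Lemma \ref{lem:lift} gives (ii).
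\end{proof}

\subsubsection{Tightness}

Write $\bar d=\min(\dg,1)$.

\begin{proposition}\label{prop:tight}
For all $p\ge1$, $n\ge2$ and $0<t\le1/2$, we have $\|\bar d(\X^n_0,\X^n_t)\|_p\le C_p\,t^{1/60}$.
\end{proposition}

\begin{proof}
Set $\varepsilon=t^{1/10}$ and $m=\min(n,\lceil1/\varepsilon\rceil)$. Write $\hat h=h/\sqrt{2n}$, and let ${\rm Av}_I$ denote the average over subsets $I\subset[n]$ of size $m$. Let $\mathcal N$ be the set of cores of arrays in $\Sn_m$ with entries in $\varepsilon\mathbb Z\cap[0,1/\varepsilon]$. Then $\log|\mathcal N|\le Ct^{-1/5}\log(1/t)$. For $\tau\in\mathcal N$ and $h\in\Sn_n$, define
\[
f_\tau(h)={\rm Av}_I\,\bar d\big(\C(\hat h_I),\tau\big),\qquad\eta(h)={\rm Av}_I\,\bar d\big(\C(\hat h_I),\C(\hat h)\big).
\]
If $m=n$, then $\eta=0$. Otherwise, Lemmas \ref{lem:sample} and \ref{lem:core} give $\|\eta\|_{L^p(\pi_n)}\le C_pm^{-1/6}\le C_pt^{1/60}$.

Suppose that $\X^n_0$ has height at most $1/\varepsilon$. Choose $I$ for which the distance in the definition of $\eta(Y^n_0)$ is at most its average. Rounding the entries of $\hat h_I$ down to $\varepsilon\mathbb Z$ keeps the array in $\Sn_m$. This gives $\tau\in\mathcal N$ with $\bar d(\X^n_0,\tau)\le\eta(Y^n_0)+C\varepsilon$. Since $|f_\tau(h)-\bar d(\C(\hat h),\tau)|\le\eta(h)$, we obtain
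\begin{equation}\label{eq:net}
\bar d(\X^n_0,\X^n_t)\le3\eta(Y^n_0)+\eta(Y^n_{c_nt})+C\varepsilon+\max_{\tau\in\mathcal N}\big|f_\tau(Y^n_{c_nt})-f_\tau(Y^n_0)\big|.
\end{equation}
By Lemma \ref{lem:sample}, the condition on the height fails with probability at most $C_qt^q$, for every $q$.

It remains to bound the maximum. Let $n_i$ be the number of rays $j\ne i$ through the foot $x_i$. A small move of $x_i$ changes $h_I$ only if $I$ contains $i$ and one such $j$. By Lemma \ref{lem:core},
\[
|\partial_if_\tau|\le\frac{Cm}{n^{3/2}}\min\Big(1,\frac{mn_i}n\Big)\qquad\pi_n\text{-a.e.}
\]
Let $B(h)\sqrt n$ be the largest number of branch points on a ray. Then $\sum_in_i\le n^{3/2}B(h)$, and so
\[
c_n\sum_i|\partial_if_\tau|^2\le Cm^3B\qquad\text{for all }\tau.
\]
Given the shape, the mean height of a foot is the number of branch points on its ray. By Jensen's inequality and Lemma \ref{lem:sample}, every moment of $B$ is bounded uniformly in $n$.

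We now use the Lyons--Zheng decomposition \cite[Theorem 5.7.1]{FOT}. It expresses $f_\tau(Y^n_{c_nt})-f_\tau(Y^n_0)$ as half the difference of the terminal values of two continuous martingales, one for the process and one for its time reversal. Each has total quadratic variation
\[
2\int_0^{c_nt}\sum_i|\partial_if_\tau|^2(Y^n_s)\,ds\le V:=Cm^3\int_0^tB(Y^n_{c_ns})\,ds.
\]
We have $\|V\|_q\le C_qt^{7/10}$ for all $q$. The exponential martingale inequality gives
\[
\PP\Big(\max_\tau\big|f_\tau(Y^n_{c_nt})-f_\tau(Y^n_0)\big|>\varepsilon\Big)\le\PP(V>t^{3/5})+4|\mathcal N|\exp\big(-t^{-2/5}/2\big).
\]
This is at most $C_qt^q$ for every $q$. Together with \eqref{eq:net} and $\bar d\le1$, it proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Closability is Proposition \ref{prop:closable}. For the variance bound, apply Proposition \ref{prop:gap} to $F^n_n$ and let $n\to\infty$, using Lemma \ref{lem:ustat}. This proves (i).

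The paths of $\X^n$ are continuous by Lemma \ref{lem:core}. The same lemma shows that $\C(H_n/\sqrt{2n})\to\T$ in probability, so the one-time marginals are tight. Stationarity, Proposition \ref{prop:tight} with $p>60$ and Kolmogorov's criterion give tightness in $C([0,\infty),\mathbb T_w)$.

To identify the limit, let $G_nv$ be the minimiser of $Q_n(u)+\|u-v\|_2^2$, and define $Gv$ from $Q$ in the same way. Mosco convergence implies that the resolvents $G_n$ converge strongly to $G$ \cite[Theorem 2.4.1]{Mos}. They are self-adjoint with spectrum in $[0,1]$. For $t>0$, the function $\phi_t(r)=e^{-t(1/r-1)}$, with $\phi_t(0)=0$, is continuous on $[0,1]$. Hence $P^n_t:=\phi_t(G_n)$ converges strongly to $P_t:=\phi_t(G)$.

On symmetric functions of $H_n$, the operator $P^n_t$ is the transition operator of $Y^n$ at time $c_nt$. On functions of $\T$, the operators $P_t$ form the semigroup of $\En$.

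Let $g_0,\ldots,g_k$ be bounded and continuous on $\mathbb T_w$, and let $t_0<\cdots<t_k$. The variables $g^n_j=g_j(\C(H_n/\sqrt{2n}))$ are uniformly bounded and converge in probability to $g_j(\T)$. Therefore
\begin{align*}
\E\prod_jg_j(\X^n_{t_j})&=\E\big[g^n_0\,P^n_{t_1-t_0}\big(g^n_1\cdots P^n_{t_k-t_{k-1}}g^n_k\big)\big]\\
&\longrightarrow\E\big[g_0(\T)\,P_{t_1-t_0}\big(g_1(\T)\cdots P_{t_k-t_{k-1}}g_k(\T)\big)\big].
\end{align*}
All subsequential limits thus have the same law. The formula shows that this law is stationary and Markov, with the self-adjoint transition semigroup $(P_t)$. This proves (ii).
\end{proof}

\subsection{Application: branch points keep their heights}

In the finite process, a branch point can move only when one of its two subtrees has shrunk to a single leaf. A trace of this survives in the limit.

\begin{corollary}\label{cor:frozen}
Let $r_0$ be the height of a branch point of $\X_0$, chosen as a measurable function of $\X_0$. Then
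\[
\lim_{t\downarrow0}\PP\big(\X_t\text{ has a branch point at height exactly }r_0\big)=1.
\]
\end{corollary}

\begin{proof}
Let $\chi(u)=\min(u^+,1)$. For $\theta\in\mathbb R$, let $F_\theta$ be the complex polynomial obtained by symmetrising
\[
\varphi(h)=e^{{\rm i}\theta h_{13}}\,\chi(h_{12}-h_{13})\,\chi(h_{34}-h_{13}),\qquad h\in\Sn_4.
\]
Where $\varphi\ne0$, the first branch point separates $\{1,2\}$ from $\{3,4\}$. A small move of one foot then leaves $h_{13}$ unchanged. So the derivatives $\partial_j\varphi$ are bounded almost everywhere, uniformly in $\theta$. By the spectral theorem, applied to the real and imaginary parts,
\[
\E|F_\theta(\X_t)-F_\theta(\X_0)|^2\le2t\,\En(F_\theta)\le Ct\qquad\text{for all }\theta.
\]

Now $\theta\mapsto F_\theta(\X_t)$ is the Fourier transform of a measure $w_t$ of mass at most one, whose atoms are exactly the heights of the branch points of $\X_t$. Average over $\theta\in[-\Theta,\Theta]$ and let $\Theta\to\infty$. Wiener's lemma gives
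\[
\E\sum_r\big(w_t(\{r\})-w_0(\{r\})\big)^2\le Ct.
\]
Since $w_0(\{r_0\})>0$, the probability that $w_t(\{r_0\})=0$ tends to zero.
\end{proof}

We close with the question left open for the discrete chain. The constant below is suggested by evaluating \eqref{eq:hopform} on polynomials.

\begin{conjecture}\label{conj}
The stationary leaf hopping chain, with edge lengths $n^{-1/2}$ and vertex masses $1/n$, and observed at times $e\,n^{5/2}t$, converges in distribution to $\X$.
\end{conjecture}

\begin{remark}
Theorem \ref{thm:gap} shows that this is the order of its relaxation time. The main missing step is an analogue of Lemma \ref{lem:lift}. We know no way of sampling a Cayley tree from $\T$ that preserves both local mass and the lengths of the branches.
\end{remark}

\end{document}
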